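\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fr}{\mathrm f}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\pari}{\partial_{\mathrm i}}
\newcommand{\pare}{\partial_{\mathrm e}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Long range order for the random field Ising model at polynomial distance from the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the Ising model on $\Z^d$, $d\geq 3$, in an independent symmetric sub-Gaussian field of strength $\eps$, and let $T_c$ be the critical temperature of the pure model. We prove long range order whenever $T<T_c$ and $\eps\leq c(T_c-T)^{C}$, where $c$ and $C$ depend only on $d$. More precisely, with high probability the disorder lowers the magnetization by no more than heating the pure model by $\eps^{1/C}$, up to an error $\eps^{1/C}$. This strengthens a theorem of Ding, Liu and Xia, in which the admissible disorder is an unspecified function of $T$. The main new ingredient is that coarse graining for the supercritical FK-Ising model works at a scale polynomial in $(T_c-T)^{-1}$.
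\end{abstract}

\section{Introduction}

Fix $d\geq 3$. Write $u\sim v$ for nearest neighbors in $\Z^d$, write $o$ for the origin, and put $\Lambda_N=[-N,N]^d\cap\Z^d$. The disorder is a family $h=\{h_v\}_{v\in\Z^d}$ of independent symmetric random variables, with law $\PP$ and expectation $\EE$, such that
\begin{equation}\label{eq-subgaussian}
\EE e^{\theta h_v}\leq e^{\theta^2/2}\quad\mbox{for all }\theta\in\mathbb R .
\end{equation}
Standard normal variables and uniform signs are examples. For $\sigma\in\{-1,1\}^{\Lambda_N}$ and $\eps\geq0$, set
\[
H^{\pm,\Lambda_N,\eps h}(\sigma)=-\sum_{\{u,v\}\subset\Lambda_N,\,u\sim v}\sigma_u\sigma_v\mp\sum_{u\in\Lambda_N,\,v\notin\Lambda_N,\,u\sim v}\sigma_u-\eps\sum_{u\in\Lambda_N}h_u\sigma_u .
\]
The random field Ising model at temperature $T>0$ is the probability measure $\mu^\pm_{T,\Lambda_N,\eps h}$ proportional to $\exp(-H^{\pm,\Lambda_N,\eps h}/T)$. Long range order is measured by the boundary influence
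\[
m_{T,\Lambda_N,\eps h}=\mu^+_{T,\Lambda_N,\eps h}(\sigma_o=1)-\mu^-_{T,\Lambda_N,\eps h}(\sigma_o=1).
\]
The limit $m_*(T)=\lim_N m_{T,\Lambda_N,0}$ is the spontaneous magnetization of the pure model, and $T_c=\sup\{T:m_*(T)>0\}$. Our main theorem compares the two quantities uniformly in the temperature.

\begin{thm}\label{thm-main}
Let $d\geq3$ and $\alpha=1/(150d^3)$. There exists $\eps_0>0$, depending only on $d$, such that for all $0<\eps\leq\eps_0$, all $T>0$ and all $N\geq1$,
\[
\PP\big(m_{T,\Lambda_N,\eps h}\geq m_*(T+\eps^\alpha)-\eps^\alpha\big)\geq1-e^{-1/\eps}.
\]
\end{thm}

\begin{cor}\label{cor-main}
For $d\geq3$ there exists $c=c(d)>0$ such that, for all $T<T_c$ and all $0<\eps\leq c(T_c-T)^{150d^3}$,
\[
\PP\big(m_{T,\Lambda_N,\eps h}\geq c\sqrt{T_c-T}\big)\geq1-e^{-1/\eps}\quad\mbox{for all }N\geq1 .
\]
\end{cor}

Imry and Ma \cite{IM75} predicted that a weak random field destroys long range order for $d=2$ and preserves it for $d\geq3$. The first statement was proved by Aizenman and Wehr \cite{AW90}. The second was proved by Imbrie \cite{Imb85} at zero temperature and by Bricmont and Kupiainen \cite{BK88} at small positive temperatures. Ding and Zhuang \cite{DZ} later found a Peierls argument for it, based on estimates from \cite{Cha83,FFS84}. In the other direction, Ding, Song and Sun \cite{DSS} showed that $m_{T,\Lambda_N,\eps h}\leq m_{T,\Lambda_N,0}$ for every field, so there is no order above $T_c$.

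The closest earlier work is that of Ding, Liu and Xia \cite{DLX}. For Gaussian disorder, every $T<T_c$ and every $\gamma>0$, they found $\eps_0(d,T,\gamma)>0$ such that $m_{T,\Lambda_N,\eps h}\geq\eps_0$ with probability at least $1-\gamma$ when $\eps\leq\eps_0$. Their proof also recovers the pure magnetization as $\eps\to0$ at fixed $T$. It gives no lower bound on $\eps_0$ in terms of $T_c-T$. Corollary~\ref{cor-main} contains their theorem, and shows that the ordered phase includes all $T\leq T_c-C\eps^\alpha$. A power law is what physicists expect: for $d=3$ the predicted shift of the critical temperature is of order $\eps^{2/\gamma_0}$, where $\gamma_0$ is the susceptibility exponent of the pure model \cite{FA79}. Our exponent is far from this value, and we do not prove a matching bound in the other direction.

The main obstacle to a quantitative result lies in the pure model. The proof in \cite{DLX} rests on Pisztora's coarse graining \cite{Pis96}, which holds up to $T_c$ by a theorem of Bodineau \cite{Bod05}; see \cite{Sev,GKPPS} for newer proofs and extensions. These proofs pass through the uniqueness of a half-space measure, with no rate. To our knowledge, no polynomial bound on the coarse graining scale was known for $d\geq3$. For comparison, the bound on the correlation length of Bernoulli percolation obtained in \cite{DKT} is $\exp(C|p-p_c|^{-2})$. We prove a polynomial bound for the FK-Ising model in Theorem~\ref{thm-coarse}, without using the results of \cite{Pis96,Bod05}. Section~\ref{sec-overview} describes the strategy and the origin of its ingredients. Section~\ref{sec-proof} proves the main estimate, with two inputs postponed to Sections~\ref{sec-coarse} and~\ref{sec-flip}.

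\section{Proof overview and preliminaries}\label{sec-overview}

We write $\beta=1/T$, $\beta_c=1/T_c$ and $\mm(\beta)=m_*(1/\beta)$. Positive constants $c,C$ depend only on $d$ and may change from line to line. The thresholds implicit in ``small'' and ``large'' also depend only on $d$.

Distances and diameters refer to the $\ell_\infty$-norm $|\cdot|$, and $\Ball(A,r)$ is the set of vertices within distance $r$ of $A$. We let $E(A)$ be the set of edges with both endpoints in $A$, and $\partial A$ the set of edges with exactly one. The endpoints of $\partial A$ inside and outside $A$ form $\pari A$ and $\pare A$ respectively. ``Connected'' refers to nearest neighbors, and ``$k$-connected'' allows steps of length at most $k$. For fixed $k$, at most $C^n$ $k$-connected sets of size $n$ contain a given vertex. By \cite[Lemma 2.1]{DP96} (see also \cite{Tim13}),
\begin{equation}\label{eq-boundary}
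\mbox{if $U$ and $U^c$ are connected and one of them is finite, then $\pari U$ is $1$-connected.}
\end{equation}

\subsection{Overview of the proof}

We will prove the following one-sided statement.

\begin{prop}\label{prop-main}
Let $\eps$ be small and $M=\lceil\eps^{-1/(140d^3)}\rceil$. For all $\beta\geq\beta_c+2/M$ and $N\geq1$, with $\PP$-probability at least $1-e^{-2/\eps}$ the mean of $\sigma_o$ satisfies
\[
\mu^+_{T,\Lambda_N,\eps h}[\sigma_o]\geq\mm(\beta-1/M)-C/M .
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-main} and Corollary~\ref{cor-main} assuming Proposition~\ref{prop-main}]
The boundary influence is nonnegative by the FKG inequality, so we may assume $T+\eps^\alpha\leq T_c$. Then $\beta'=1/(T+\eps^\alpha)$ satisfies $\beta'\geq\beta_c$ and $\beta-\beta'\geq\eps^\alpha/T_c^2\geq2/M$. Also $C/M\leq\eps^\alpha$. By spin flip symmetry,
\[
2m_{T,\Lambda_N,\eps h}=\mu^+_{T,\Lambda_N,\eps h}[\sigma_o]+\mu^+_{T,\Lambda_N,-\eps h}[\sigma_o].
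\]
The theorem follows by applying the proposition to $h$ and to $-h$. For the corollary we use the mean-field bound of \cite{ABF87} (see also \cite{DT16}):
\begin{equation}\label{eq-meanfield}
m_*(T)\geq c\sqrt{T_c-T}\quad\mbox{for }0<T\leq T_c .
\end{equation}
If the constant in the corollary is small, then $\eps\leq\eps_0$ and $\eps^\alpha$ is at most a small multiple of $T_c-T$. So \eqref{eq-meanfield} gives $m_*(T+\eps^\alpha)-\eps^\alpha\geq c\sqrt{T_c-T}$.
\end{proof}

The proof of Proposition~\ref{prop-main} has two parts. The first is a Peierls argument on blocks of side $R$, which works when $\eps$ is below a negative power of $R$. Flipping the field together with the spins is the idea of \cite{DZ}. Doing so in the holes of a coarse grained FK contour, with good blocks shielding the contour from distant disorder, is the idea of \cite{DLX}. We keep the spins of the large clusters in the conditioning. This gives a direct bound on the probability of a contour, and removes the need for the exponential mixing estimates used in \cite{DLX}.

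The second part shows that $R$ can be a power of $M$. For some inverse temperature in any given interval, the plus and free energy densities in a domain of width $L$ differ by $O(1/L)$. An inequality of Lebowitz \cite{Leb77}, summed along a line as in \cite{LP81}, then gives order under free boundary conditions up to distances somewhat smaller than $L$. This is not enough for coarse graining. It does imply, however, that a field of size $1/L$ makes the free state close to the plus state. We use this to decouple the core of the domain from its boundary, and then vary the temperature \emph{in the core only}. The energy difference improves to $O(L^{-3/2})$, so free tubes of width $L$ stay ordered over lengths of order $L^{3/2}$. The implicit constants are powers of $M$. Local uniqueness of large clusters then follows by revealing shells one at a time, a standard device (see \cite{Pis96}). A qualitative comparison of boundary conditions below surface order is also the key step in \cite{Bod05,Sev,GKPPS}.

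\subsection{Correlation inequalities and the FK-Ising model}\label{sec-fk}

Let $V$ be finite, let $J=(J_e)$ be nonnegative couplings and let $g=(g_x)$ be a nonnegative field. Write $\sigma_A=\prod_{x\in A}\sigma_x$, and regard an edge as a two-point set. The free measure $\av{\cdot}^\fr_{V,J,g}$ has weights $\exp(\sum_{e\in E(V)}J_e\sigma_e+\sum_{x\in V}g_x\sigma_x)$. The plus measure $\av{\cdot}^+_{V,J,g}$ also includes the edges of $\partial V$, with $\sigma=1$ outside $V$. The partition functions are $Z^\fr_{V,J,g}$ and $Z^+_{V,J,g}$. A number in place of $J$ or $g$ stands for a constant function, and we omit $g$ when it vanishes.

We use the following facts from \cite[Chapter 3]{FV17}. By Griffiths' inequalities, $\av{\sigma_A}\geq0$ and $\av{\sigma_A\sigma_B}\geq\av{\sigma_A}\av{\sigma_B}$. Hence $\av{\sigma_A}$ increases with $J$ and $g$, increases with $V$ in the free case, and decreases with $V$ in the plus case. By the FKG inequality, the measures increase stochastically with the field, whatever its sign. We also need a consequence of the Simon--Lieb inequality (see \cite[Section 2]{DT16}):
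\begin{equation}\label{eq-simon}
\sum_{x\in\pari\Lambda_\ell}\av{\sigma_o\sigma_x}^\fr_{\Lambda_\ell,\beta_c}\geq c\quad\mbox{for all }\ell\geq1 .
\end{equation}

Let $F$ be a finite edge set with parameters $p_e\in(0,1]$, and let $\xi$ be a partition of its endpoints. The FK-Ising measure $\phi^\xi_F$ on $\{0,1\}^F$ has weights $2^{k^\xi(\omega)}\prod_ep_e^{\omega_e}(1-p_e)^{1-\omega_e}$. Here $k^\xi$ counts open clusters after each class of $\xi$ is wired into one point. These measures have the domain Markov property and increase stochastically with the wiring and with $(p_e)$ \cite{Gri06}.

Put $p(b)=1-e^{-2b}$. With $p_e\equiv p(b)$, let $\phi^\fr_{V,b}$ be the measure on $E(V)$ without wiring, and let $\phi^+_{V,b}$ be the measure on $E(V)\cup\partial V$ with $\pare V$ wired. For $\#\in\{\fr,+\}$, the Edwards--Sokal coupling gives
\begin{equation}\label{eq-ES}
\begin{gathered}
\phi^\fr_{V,b}(x\leftrightarrow y)=\av{\sigma_x\sigma_y}^\fr_{V,b},\qquad
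\phi^+_{V,b}(x\leftrightarrow\pare V)=\av{\sigma_x}^+_{V,b},\\
\phi^\#_{V,b}(\omega_e=1)=\tfrac12p(b)\big(1+\av{\sigma_e}^\#_{V,b}\big).
\end{gathered}
\end{equation}
In particular, if $E(V)\subset F$ and all $p_e\geq p(b)$, then
\begin{equation}\label{eq-conditional}
\phi^\xi_F\big(x\leftrightarrow y\mbox{ in }V\ \big|\ \omega|_{F\setminus E(V)}\big)\geq\av{\sigma_x\sigma_y}^\fr_{V,b}.
\end{equation}

For the model with disorder we use the coupling in the following form. From now on set $h_x=0$ outside $\Lambda_N$. Let $E_N=E(\Lambda_N)\cup\partial\Lambda_N$, and set $p_e=p(\beta)$ on $E_N$ and $p_e=1$ elsewhere. A \emph{configuration} is a pair $(\sigma,\omega)$ on all of $\Z^d$ such that every edge outside $E_N$ is open, $\sigma$ is constant on open clusters, and $\sigma=1$ on the infinite cluster. Its weight is
\[
W_h(\sigma,\omega)=\prod_{e\in E_N}p_e^{\omega_e}(1-p_e)^{1-\omega_e}\exp\Big(\beta\eps\sum_xh_x\sigma_x\Big).
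\]
Let $\mathcal Z(h)$ be the total weight and $\pi_h=W_h/\mathcal Z(h)$. Summing over $\omega$ gives the Ising weight of $\sigma$ times $e^{-\beta|E_N|}$. So the spin marginal of $\pi_h$ is $\mu^+_{T,\Lambda_N,\eps h}$.

\subsection{Framework of coarse graining}

Fix an integer $R\geq1$. Vertices and sets of the coarse lattice are written in sans serif. Let $B_{\mathsf v}=R\mathsf v+\{0,\ldots,R-1\}^d$ and $B_{\mathsf A}=\bigcup_{\mathsf v\in\mathsf A}B_{\mathsf v}$. Call $x$ \emph{long} if an open path joins it to a vertex at distance $5R$. Call $\mathsf v$ \emph{good} if the following two conditions hold, and \emph{bad} otherwise.
\begin{enumerate}
\item[(G1)] $B_{\mathsf v}$ contains a long vertex.
\item[(G2)] Any two long vertices of $R\mathsf v+\Lambda_{2R}$ are joined by an open path in $R\mathsf v+\Lambda_{3R}$.
\end{enumerate}
These conditions depend only on the edges in $E(R\mathsf v+\Lambda_{7R})$. The next result is proved in Section~\ref{sec-coarse}.

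\begin{thm}\label{thm-coarse}
Let $\kappa=126d+13$, let $M$ be a large integer, and let $M^\kappa\leq R\leq2M^\kappa$. Suppose that $F\supset E(R\mathsf v+\Lambda_{7R})$ and that $p_e\geq p(\beta_c+2/M)$ for all $e\in F$. Then for every $\xi$,
\[
\phi^\xi_F(\mathsf v\mbox{ is bad})\leq e^{-M}.
\]
\end{thm}

If $\mathsf v$ is good in a configuration $(\sigma,\omega)$, then the long vertices of $R\mathsf v+\Lambda_{2R}$ have a common spin, which we call the \emph{label} of $\mathsf v$. Good vertices $\mathsf u,\mathsf v$ at distance $1$ have the same label, because $B_{\mathsf u}\subset R\mathsf v+\Lambda_{2R}$. We say that $\mathsf v$ is \emph{plus} if it is good with label $1$. All but finitely many vertices are plus.

\section{Proof of Proposition~\ref{prop-main}}\label{sec-proof}

In this section $\eps$ is small, $M$ and $\beta$ are as in Proposition~\ref{prop-main}, and
\[
R=M^\kappa,\qquad L=M^3R^d .
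\]
Since $L^d\leq M^{131d^3}$ and $\eps\leq CM^{-140d^3}$, we have
\begin{equation}\label{eq-small}
\eps M^5L^d\leq1 .
\end{equation}
We also note that \eqref{eq-subgaussian} and a union bound over signs give, for finite $Y$ and $t>0$,
\begin{equation}\label{eq-abs}
\PP\Big(\sum_{x\in Y}|h_x|>t\Big)\leq2^{|Y|}e^{-t^2/(2|Y|)} .
\end{equation}

\subsection{Localizing the disorder}

Let $\mathsf D$ be a finite set, let $D=B_{\mathsf D}$, and let $F=E(D)\cup\partial D$. The open edges outside $F$ split $\Z^d$ into \emph{exterior clusters}. Each vertex of $D$ is an exterior cluster by itself. An exterior cluster is \emph{loose} if it meets $D\cup\pare D$ and has diameter less than $10R$, and is \emph{rigid} otherwise. Thus rigid clusters avoid $D$, and
\begin{equation}\label{eq-rigid}
\mbox{every vertex of $\pare D$ in a rigid cluster is long and lies in $B_{\mathsf u}$ for some $\mathsf u\in\pare\mathsf D$.}
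\end{equation}

An \emph{exterior datum} $\zeta$ consists of states for the edges outside $F$, open off $E_N$, and of a spin for each rigid cluster, equal to $1$ for the infinite one. Every configuration has an exterior datum. We call $\zeta$ \emph{aligned} if all rigid clusters meeting $\pare D$ have the same spin.

Let $\phi^\zeta$ be the FK-Ising measure on $F$, with the parameters $p_e$ used for $W_h$, in which two vertices are wired if they lie in the same exterior cluster or both lie in rigid clusters. It does not depend on the spins in $\zeta$. For $\mathcal G\subset\{0,1\}^F$, let $W_h(\zeta,\mathcal G)$ be the total weight of configurations with datum $\zeta$ and $\omega|_F\in\mathcal G$. We write $W_h(\zeta)$ when $\mathcal G=\{0,1\}^F$. Finally, put
\[
\Theta_{\mathsf D}=\beta\eps\sum_{x\in\Ball(D,10R)}|h_x| .
\]

\begin{lem}\label{lem-local}
There is a number $a(\zeta)>0$, depending neither on $h$ nor on the spins in $\zeta$, with the following property. Put $u_h(\zeta)=a(\zeta)\exp(\beta\eps\sum h_x\sigma_x)$, where the sum is over the vertices of rigid clusters. Then
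\[
W_h(\zeta,\mathcal G)\leq e^{\Theta_{\mathsf D}}u_h(\zeta)\phi^\zeta(\mathcal G).
\]
If $\zeta$ is aligned, then also $W_h(\zeta,\mathcal G)\geq e^{-\Theta_{\mathsf D}}u_h(\zeta)\phi^\zeta(\mathcal G)$.
\end{lem}

\begin{proof}
Fix $\zeta$ and $\omega|_F$, open off $E_N$. Let $k$ be the number of $\omega$-clusters that contain no rigid cluster. If $\omega$ joins two rigid clusters of opposite spins, there is no admissible $\sigma$. This cannot happen when $\zeta$ is aligned. Otherwise there are exactly $2^k$ admissible $\sigma$. The number of clusters counted by $\phi^\zeta$ is $k+1$ if some rigid cluster meets $\pare D$ and is $k$ if none does, and this alternative does not depend on $\omega|_F$. Loose clusters lie in $\Ball(D,10R)$, so their field contributes a factor between $e^{-\Theta_{\mathsf D}}$ and $e^{\Theta_{\mathsf D}}$. Summing over $\omega|_F\in\mathcal G$ proves the lemma, with $a(\zeta)=\sum_{\omega|_F}2^k\prod_{e\in E_N}p_e^{\omega_e}(1-p_e)^{1-\omega_e}$.
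\end{proof}

\subsection{Proof of Proposition~\ref{prop-main}}

We need three estimates. The first is the Peierls bound, proved in Section~\ref{sec-peierls}.

\begin{prop}\label{prop-peierls}
Suppose $\beta\leq M$. For each $\mathsf v\in\Z^d$, with $\PP$-probability at least $1-e^{-3/\eps}$ we have $\pi_h(\mathsf v\mbox{ is not plus})\leq e^{-cM}$.
\end{prop}

The second concerns the pure model and is proved in Section~\ref{sec-free-plus}.

\begin{lem}\label{lem-long}
Suppose $\beta\leq M$. If $F\supset E(\Lambda_{2L})$ and all $p_e\geq p(\beta)$, then $\phi^\xi_F(o\mbox{ is long})\geq\mm(\beta-1/M)-C/M$ for every $\xi$.
\end{lem}

The third is a version of the estimates in \cite{Cha83,FFS84,DZ} for sets that need not be connected. It is proved in Section~\ref{sec-flip}. Let $h^A$ be the field $h$ with its sign reversed on $A$. Let $\mathfrak A_n(\mathsf v)$ be the family of finite sets $\mathsf A$ such that $\pare\mathsf A\cup\{\mathsf v\}$ is contained in a connected set of at most $n$ vertices.

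\begin{lem}\label{lem-flip}
Let $\mathsf v\in\Z^d$, let $r\geq1$ be an integer and let $\lambda>0$. Suppose that $s=\beta\eps r^{d/2}/\lambda$ is small. With $\PP$-probability at least $1-e^{-c/s^2}$,
\[
\mathcal Z(h^A)\leq e^{\lambda n}\mathcal Z(h)\quad\mbox{for all $n\geq1$ and $\mathsf A\in\mathfrak A_n(\mathsf v)$, where }A=r\mathsf A+\{0,\ldots,r-1\}^d .
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
\emph{The case $\beta\leq M$.} Take $\mathsf D=\Lambda_{2L/R}$, so that $D\supset\Lambda_{2L}$. By \eqref{eq-abs} and \eqref{eq-small},
\[
\PP(\Theta_{\mathsf D}>1/M)\leq\exp\Big(CL^d-\frac{c}{\eps^2M^4L^d}\Big)\leq e^{-3/\eps}.
\]
Let $\mathcal P$ be the event that the origin of the coarse lattice and all vertices of $\pare\mathsf D$ are plus. We apply Proposition~\ref{prop-peierls} to these vertices, of which there are at most $CL^d$. Since $L$ is a power of $M$, with $\PP$-probability at least $1-e^{-2/\eps}$ we have both $\Theta_{\mathsf D}\leq1/M$ and $\pi_h(\mathcal P^c)\leq1/M$. Fix such an $h$.

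On $\mathcal P$ the exterior datum is aligned, by \eqref{eq-rigid}. For aligned $\zeta$, Lemma~\ref{lem-local} gives $\pi_h(o\mbox{ is long}\mid\zeta)\geq e^{-2/M}\phi^\zeta(o\mbox{ is long})$. Together with Lemma~\ref{lem-long}, this yields
\[
\pi_h(o\mbox{ is long})\geq\mm(\beta-1/M)-C/M .
\]
If $o$ is long and $\mathcal P$ occurs, then $\sigma_o=1$. If $o$ is not long, its cluster $\mathcal C$ lies in $\Lambda_{5R}$, and the mean of $\sigma_o$ given $\omega$ is $\tanh(\beta\eps\sum_{x\in\mathcal C}h_x)\geq-1/M$. Therefore $\pi_h[\sigma_o]\geq\pi_h(o\mbox{ is long})-3/M$, as required.

\emph{The case $\beta>M$.} Here the argument of \cite{DZ} applies directly. If $\sigma_o=-1$, let $A\subset\Lambda_N$ be the connected component of minus spins containing $o$, together with the finite components of its complement. The spins disagree across every edge of $\partial A$. Reversing both $\sigma$ and $h$ on $A$ shows that a given $A$ occurs with probability at most $e^{-2\beta|\partial A|}\mathcal Z(h^A)/\mathcal Z(h)$.

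Suppose $|\partial A|=j$. By \eqref{eq-boundary}, $\pare A$ is a $1$-connected set of size at most $j$. It surrounds $o$, so it comes within distance $j$ of $o$, and it determines $A$. Hence there are at most $C^j$ such sets $A$, and they all belong to $\mathfrak A_{C_1j}(o)$ for an integer $C_1=C_1(d)$. Apply Lemma~\ref{lem-flip} with $r=1$ and $\lambda=\beta/C_1$. With $\PP$-probability at least $1-e^{-c/\eps^2}$ we get $\pi_h(\sigma_o=-1)\leq\sum_{j\geq1}C^je^{-\beta j}\leq1/M$, and so $\pi_h[\sigma_o]\geq1-2/M$.
\end{proof}

\subsection{The Peierls estimate}\label{sec-peierls}

\begin{proof}[Proof of Proposition~\ref{prop-peierls}]
A \emph{contour} is an $8$-connected component of the set of bad vertices. Let $\mathfrak G_n$ be the family of $8$-connected sets of size $n$ at distance at most $n$ from $\mathsf v$. Then $|\mathfrak G_n|\leq C^n$.

We claim that if $\mathsf v$ is not plus, then some contour belongs to $\bigcup_n\mathfrak G_n$. This is clear if $\mathsf v$ is bad. Otherwise, the connected component of $\mathsf v$ among good vertices with label $-1$ is finite. Let $\mathsf U$ be the infinite component of its complement. All vertices of $\pari\mathsf U$ are bad, since adjacent good vertices share their label. By \eqref{eq-boundary} the set $\pari\mathsf U$ is $1$-connected, and it meets every axis-parallel ray from $\mathsf v$. The contour containing it proves the claim.

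For $\mathsf G\in\mathfrak G_n$ put $\mathsf D=\Ball(\mathsf G,7)$. This is a connected set of size at most $Cn$. If $\mathsf G$ is a contour, then every vertex of $\pare\mathsf D$ is good. Each component $\mathsf U$ of $\mathsf D^c$ has a connected complement. So by \eqref{eq-boundary} the label is constant on $\pari\mathsf U$, and we call it the label of $\mathsf U$. For a union $\mathsf A$ of finite components of $\mathsf D^c$, let $\mathcal E(\mathsf G,\mathsf A)$ be the event that $\mathsf G$ is a contour and that $\mathsf A$ consists of exactly those components whose label differs from that of the infinite component. Given $\mathsf G$, there are at most $2^{|\pare\mathsf D|}\leq C^n$ choices of $\mathsf A$. Each belongs to $\mathfrak A_{Cn}(\mathsf v)$, because $\pare\mathsf A\subset\mathsf D$.

Fix $\mathsf G$ and $\mathsf A$, put $A=B_{\mathsf A}$, and consider exterior data relative to $\mathsf D$. The event $\mathcal G$ that all vertices of $\mathsf G$ are bad depends only on $\omega|_F$. The set $\mathsf G$ contains at least $n/29^d$ vertices $\mathsf u$ at mutual distances at least $15$, and their boxes $R\mathsf u+\Lambda_{7R}$ are disjoint. By the domain Markov property and Theorem~\ref{thm-coarse},
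\begin{equation}\label{eq-all-bad}
\phi^\zeta(\mathcal G)\leq e^{-cMn}\quad\mbox{for every }\zeta .
\end{equation}

Let $\zeta$ be the datum of a configuration in $\mathcal E(\mathsf G,\mathsf A)$. A rigid cluster is connected and avoids $D$, so it lies in $B_{\mathsf U}$ for a single component $\mathsf U$ of $\mathsf D^c$. If it meets $\pare D$, its spin is the label of $\mathsf U$, by \eqref{eq-rigid}. Let $\zeta^A$ be obtained by reversing the spins of all rigid clusters in $A$. The infinite cluster is not affected, so $\zeta^A$ is an exterior datum. By the choice of $\mathsf A$ it is aligned. Moreover $u_h(\zeta)=u_{h^A}(\zeta^A)$, and $\Theta_{\mathsf D}$ is the same for $h$ and $h^A$. Both parts of Lemma~\ref{lem-local}, with \eqref{eq-all-bad}, now give
\[
W_h(\zeta,\mathcal G)\leq e^{\Theta_{\mathsf D}-cMn}u_{h^A}(\zeta^A)\leq e^{2\Theta_{\mathsf D}-cMn}W_{h^A}(\zeta^A).
\]
The map $\zeta\mapsto\zeta^A$ is injective. Summing over $\zeta$, we obtain
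\begin{equation}\label{eq-contour}
\pi_h(\mathcal E(\mathsf G,\mathsf A))\leq e^{2\Theta_{\mathsf D}-cMn}\,\frac{\mathcal Z(h^A)}{\mathcal Z(h)} .
\end{equation}

It remains to control the disorder. By \eqref{eq-small} and $\beta\leq M$, we have $R^d\leq1/\eps$ and $(\beta^2\eps^2R^d)^{-1}\geq M/\eps$. So \eqref{eq-abs} gives $\PP(\Theta_{\mathsf D}>n)\leq e^{-cnM/\eps}$ for each $\mathsf G\in\mathfrak G_n$. We take a union bound over $n$ and $\mathsf G$, and apply Lemma~\ref{lem-flip} with $r=R$ and $\lambda=1$. Outside an event of probability at most $Ce^{-cM/\eps}\leq e^{-3/\eps}$, the right side of \eqref{eq-contour} is at most $e^{Cn-cMn}$ for all $n$, $\mathsf G$ and $\mathsf A$. In that case $\pi_h(\mathsf v\mbox{ is not plus})\leq\sum_{n\geq1}C^ne^{-cMn}$, which proves the proposition.
\end{proof}

\section{Coarse graining at a polynomial scale}\label{sec-coarse}

This section concerns only the pure model, and $M$ is any large integer. In Section~\ref{sec-free-plus} we compare free and plus boundary conditions in a cube. In Section~\ref{sec-tube} we improve the comparison and obtain order in long tubes. Theorem~\ref{thm-coarse} is deduced in Section~\ref{sec-unique}. Except in the proof of Lemma~\ref{lem-long}, the integer $L\geq2$ is now a free parameter.

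\subsection{Free versus plus boundary conditions}\label{sec-free-plus}

We begin with a finite volume form of the classical fact that the two energy densities agree at almost every temperature.

\begin{lem}\label{lem-energy}
For every $b_0\geq0$ and $L\geq2$ there exists $b\in[b_0,b_0+1/M]$ such that
\[
\av{\sigma_e}^+_{\Lambda_{2L},b,1/L}-\av{\sigma_e}^\fr_{\Lambda_{2L},b}\leq C(1+b_0)M/L\quad\mbox{for all }e\in E(\Lambda_L).
\]
\end{lem}

\begin{proof}
For an edge $e$ at $o$, put $\delta(b)=\av{\sigma_e}^+_{\Lambda_L,b,1/L}-\av{\sigma_e}^\fr_{\Lambda_L,b}$. By symmetry this does not depend on $e$. By monotonicity in the domain it bounds the differences in the statement.

Let $V=\Lambda_{\lfloor L/2\rfloor}$ and $\Phi(b)=\log Z^+_{V,b,1/L}-\log Z^\fr_{V,b}$. On our interval, $0\leq\Phi\leq C(1+b_0)L^{d-1}$. Since $V\subset x+\Lambda_L$ for each $x\in V$, Griffiths' inequalities give
\[
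\Phi'(b)\geq\sum_{e\in E(V)}\big(\av{\sigma_e}^+_{V,b,1/L}-\av{\sigma_e}^\fr_{V,b}\big)\geq cL^d\delta(b).
\]
The mean value theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-long}]
Take $b\leq\beta$ from Lemma~\ref{lem-energy} with $b_0=\beta-1/M$ and $L=M^3R^d$. Couple $\phi^\fr_{\Lambda_{2L},b}$ and $\phi^+_{\Lambda_{2L},b}$ monotonically. By \eqref{eq-ES}, the two samples differ somewhere on $E(\Lambda_{5R})$ with probability at most $CR^dM^2/L=C/M$. Under the second measure, $o$ is long with probability at least $\av{\sigma_o}^+_{\Lambda_{2L},b}\geq\mm(b_0)$. The first measure is dominated by the restriction of $\phi^\xi_F$, and the lemma follows.
\end{proof}

The next lemma is Lebowitz's inequality \cite{Leb77} summed along a path.

\begin{lem}\label{lem-path}
Suppose $J\geq\beta_c+1/M$ and $g\geq0$. Write $\av{\cdot}=\av{\cdot}^+_{V,J,g}$ and $\av{\cdot}'=\av{\cdot}^\fr_{V,J}$. For every path $\gamma$ in $V$ from $x$ to $y$,
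\[
\frac{\av{\sigma_x\sigma_y}'}{\av{\sigma_x\sigma_y}}\geq1-CM^2\sum_{e\in\gamma}\big(\av{\sigma_e}-\av{\sigma_e}'\big).
\]
\end{lem}

\begin{proof}
By Griffiths' inequalities and \eqref{eq-meanfield},
\begin{equation}\label{eq-plus-two-point}
\av{\sigma_x\sigma_z}\geq\mm(\beta_c+1/M)^2\geq c/M\quad\mbox{for all }z\in V.
\end{equation}
Let $\sigma$ and $\sigma'$ be independent samples of the two measures, and put $\tau_z=\sigma_z\sigma'_z$. Given $\tau$, the law of $\sigma$ is an Ising measure with couplings $J_e(1+\tau_e)\geq0$ and a nonnegative field. So $\sigma_e$ has nonnegative conditional mean. It follows that for $e=\{z,z'\}$ the variables
\[
\sigma_e(1-\tau_e)(1\pm\tau_x\tau_z)=(\sigma_e-\sigma'_e)(1\pm\sigma_x\sigma_z\sigma'_x\sigma'_z)
\]
have nonnegative means. Put $\rho(z)=\av{\sigma_x\sigma_z}'/\av{\sigma_x\sigma_z}$. Expanding the product gives
\[
\av{\sigma_e}-\av{\sigma_e}'\geq\av{\sigma_x\sigma_z}\av{\sigma_x\sigma_{z'}}\,|\rho(z)-\rho(z')|\geq cM^{-2}|\rho(z)-\rho(z')| .
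\]
Now sum along $\gamma$ and use $\rho(x)=1$.
\end{proof}

We deduce that a weak field brings the free measure close to the plus measure.

\begin{lem}\label{lem-field}
Let $L\geq2$ and $n=\lceil\sqrt L\,\rceil$. There exists $b\in[\beta_c+1/M,\beta_c+2/M]$ such that
\[
\av{\sigma_o}^+_{\Lambda_{3L},b,1/L}-\av{\sigma_o}^\fr_{\Lambda_{3L},b,L^{-1}\mathbf 1_{\Lambda_{2n}}}\leq CM^3L^{-1/2}.
\]
\end{lem}

\begin{proof}
Take $b$ from Lemma~\ref{lem-energy} with $b_0=\beta_c+1/M$. Write $\av{\cdot}=\av{\cdot}^+_{\Lambda_{2L},b,1/L}$ and $\av{\cdot}'=\av{\cdot}^\fr_{\Lambda_{2L},b}$. Any $x,y\in\Lambda_n$ are joined in $\Lambda_n$ by a path of length at most $2dn$. So Lemma~\ref{lem-path} gives $\av{\sigma_x\sigma_y}'\geq(1-\eta)\av{\sigma_x\sigma_y}$ with $\eta=CM^3L^{-1/2}$. We may assume $\eta\leq1$. For $X=\sum_{x\in\Lambda_n}\sigma_x$ we obtain
\[
\sqrt{\av{X^2}'}\geq(1-\eta)\av{X}\geq\av{X}-\eta|\Lambda_n| .
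\]
The function $\psi(t)=\log\av{e^{tX}}'=\log\av{\cosh(tX)}'$ is convex and vanishes at $0$. The function $u\mapsto\cosh\sqrt u$ is convex as well. Hence
\[
\av{X}^\fr_{\Lambda_{2L},b,L^{-1}\mathbf 1_{\Lambda_n}}=\psi'(1/L)\geq L\psi(1/L)\geq L\log\cosh\big(L^{-1}\sqrt{\av{X^2}'}\big)\geq\sqrt{\av{X^2}'}-L\log2 .
\]
Since $|\Lambda_n|\geq L^{3/2}$, some $x\in\Lambda_n$ satisfies
\[
\av{\sigma_x}^+_{\Lambda_{2L},b,1/L}-\av{\sigma_x}^\fr_{\Lambda_{2L},b,L^{-1}\mathbf 1_{\Lambda_n}}\leq\eta+L^{-1/2}.
\]
We have $\Lambda_{2L}\subset x+\Lambda_{3L}$ and $\Lambda_n\subset x+\Lambda_{2n}$. The lemma follows by monotonicity and translation.
\end{proof}

\subsection{Order in long tubes}\label{sec-tube}

Put $\bar\beta=\beta_c+2/M$. The point of the next proposition is that the exponent $3/2$ is larger than $1$.

\begin{prop}\label{prop-tube}
Let $w\geq M^{16}$ be an integer. Let $I$ be an axis-parallel lattice segment with endpoints $x,y$ and length $k\leq M^{-7}w^{3/2}$. Then
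\[
\av{\sigma_x\sigma_y}^\fr_{\Ball(I,w),\bar\beta}\geq c/M .
\]
\end{prop}

\begin{proof}
Let $L=\lfloor w/10\rfloor$, and take $n$ and $b$ from Lemma~\ref{lem-field}. Consider the nested rectangular boxes
\[
K=\Ball(I,L),\qquad U=\Ball(I,5L),\qquad V=\Ball(I,9L).
\]
Put $S=\pare U$ and $a=(k+L)L^{d-2}$, so that $|S|\leq Ca$. Let $t_0=\beta_c+1/M$ and $t_1=\bar\beta$. For $t\in[t_0,t_1]$, let $J^t$ equal $t$ on $E(K)$ and $b$ on all other edges. Define
\[
\Psi(t)=\log Z^+_{V,J^t}-\log Z^\fr_{V,J^t}.
\]
The obvious bound on the variation of $\Psi$ is $Ca$. We claim that
\begin{equation}\label{eq-Psi}
\Psi(t_1)-\Psi(t_0)\leq CaM^3L^{-1/2}.
\end{equation}

\noindent\emph{Proof of \eqref{eq-Psi}.} Let $g=L^{-1}\mathbf 1_{\Ball(S,2n)}$. Then $\sum_zg_z\leq Can/L\leq CaL^{-1/2}$. Inserting the field $g$ changes each logarithm of a partition function by at most this sum. So it suffices to prove \eqref{eq-Psi} with the field present. For $\#\in\{\fr,+\}$ and $i\in\{0,1\}$, write $Z^\#_i$ and $\av{\cdot}^\#_i$ for the model $(V,J^{t_i},g)$.

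For spins $\sigma_S$ on $S$, let $Z_i(\sigma_S)$ be the partition function of $(U,J^{t_i},g)$ with these boundary spins, and put $G=\log(Z_1(\sigma_S)/Z_0(\sigma_S))$. Each vertex of $S$ has one neighbor in $U$, so changing one spin changes $G$ by at most $4b$. Summing first over the spins in $U$ gives
\[
Z^\#_1/Z^\#_0=\av{e^G}^\#_0=1/\av{e^{-G}}^\#_1 .
\]
By Jensen's inequality,
\begin{equation}\label{eq-jensen}
\log(Z^+_1/Z^+_0)-\log(Z^\fr_1/Z^\fr_0)\leq\av{G}^+_1-\av{G}^\fr_0 .
\end{equation}

Let $\av{\cdot}$ be either of the two measures on the right, and let $\nu=\av{\cdot}^+_{V\setminus K,b,1/L}$. All edges with an endpoint in $V\setminus K$ have coupling $b$, and $g\leq1/L$. Conditioning on the spins in $K$ and using the FKG inequality, we see that $\nu$ dominates the marginal of $\av{\cdot}$ on $V\setminus K$. A monotone coupling gives
\[
|\av{G}-\nu[G]|\leq2b\sum_{z\in S}\big(\nu[\sigma_z]-\av{\sigma_z}\big).
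\]
For $z\in S$ we have $z+\Lambda_{3L}\subset V\setminus K$, and $g=1/L$ on $z+\Lambda_{2n}$. By Griffiths' inequalities,
\[
\nu[\sigma_z]\leq\av{\sigma_o}^+_{\Lambda_{3L},b,1/L}\quad\mbox{and}\quad\av{\sigma_z}\geq\av{\sigma_o}^\fr_{\Lambda_{3L},b,L^{-1}\mathbf 1_{\Lambda_{2n}}}.
\]
So Lemma~\ref{lem-field} shows that both terms on the right of \eqref{eq-jensen} are within $CaM^3L^{-1/2}$ of $\nu[G]$. This proves \eqref{eq-Psi}.

\smallskip
By \eqref{eq-Psi} and the mean value theorem, there is $t\in[t_0,t_1]$ with
\[
\Psi'(t)=\sum_{e\in E(K)}\big(\av{\sigma_e}^+_{V,J^t}-\av{\sigma_e}^\fr_{V,J^t}\big)\leq CaM^4L^{-1/2}.
\]
All summands are nonnegative. The translates $I+u$, with $u\in\Lambda_L$ orthogonal to the direction of $I$, are $(2L+1)^{d-1}$ disjoint segments in $K$. One of them contributes at most $CM^4(k+L)L^{-3/2}$ to the sum. By our assumptions on $k$ and $w$, this is at most $CM^{-3}$. For this $u$, Lemma~\ref{lem-path} and \eqref{eq-plus-two-point} give
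\[
\av{\sigma_{x+u}\sigma_{y+u}}^\fr_{V,J^t}\geq(1-C/M)\av{\sigma_{x+u}\sigma_{y+u}}^+_{V,J^t}\geq c/M .
\]
Since $V-u\subset\Ball(I,w)$ and $J^t\leq\bar\beta$, the proposition follows by monotonicity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-coarse}}\label{sec-unique}

Let $M^\kappa\leq R\leq2M^\kappa$ and fix $w=M^{84d+14}$. Then
\begin{equation}\label{eq-scales}
M^{-7}w^{3/2}=M^{\kappa+1}\geq8R\quad\mbox{and}\quad R/w\geq M^{42d-1}.
\end{equation}
Define the shell $\Sigma_r=\{z:r\leq|z|\leq r+2w\}$. We need to connect points on its inner boundary with probability much larger than $w/R$. Using \eqref{eq-simon} at scale $w$ would cost too much. We therefore use it at scale $M^{16}$ and continue through tubes of increasing width. Critical estimates such as \eqref{eq-simon} are used to obtain polynomial connection bounds in a similar way in \cite{Cerf,Pei}.

\begin{lem}\label{lem-shell}
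If $2R\leq r\leq3R$ and $|x|=|y|=r$, then $\av{\sigma_x\sigma_y}^\fr_{\Sigma_r,\bar\beta}\geq M^{-41d}$.
\end{lem}

\begin{proof}
Write $\chi(z,z')=\av{\sigma_z\sigma_{z'}}^\fr_{\Sigma_r,\bar\beta}$. By Griffiths' inequalities, $\chi(z,z'')\geq\chi(z,z')\chi(z',z'')$. By symmetry we may assume that the first coordinate of $x$ is $r$.

Let $\ell_0=M^{16}$. By \eqref{eq-simon} and symmetry, some $u\in\Lambda_{\ell_0}$ with first coordinate $-\ell_0$ satisfies $\av{\sigma_o\sigma_u}^\fr_{\Lambda_{\ell_0},\beta_c}\geq c\ell_0^{1-d}$. Put $x^0=x-u$. Then $x^0+\Lambda_{\ell_0}\subset\Sigma_r$, so $\chi(x,x^0)\geq cM^{-16(d-1)}$.

With $\mathbf e_1,\ldots,\mathbf e_d$ the coordinate vectors, define
\[
\ell_{j+1}=\min\big\{w,\ \ell_j+\lfloor M^{-7}\ell_j^{3/2}\rfloor\big\},\qquad x^j=x^0+(\ell_j-\ell_0)\mathbf e_1 .
\]
The first coordinate of $x^j$ is $r+\ell_j$, and the others are at most $r+\ell_0$ in absolute value. So all points within distance $\ell_j$ of the segment $[x^j,x^{j+1}]$ lie in $\Sigma_r$. Proposition~\ref{prop-tube}, with width $\ell_j$, gives $\chi(x^j,x^{j+1})\geq c/M$. By induction, $\ell_j\geq\min\{w,M^{14+2(3/2)^j}\}$. Since $(3/2)^{4d}\geq42d$ for $d\geq3$, we have $\ell_{4d}=w$. Thus $x'=x^{4d}$ satisfies $|x'|=r+w$ and $\chi(x,x')\geq cM^{-20d+16}$. Construct $y'$ from $y$ in the same way.

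The points $x'$ and $y'$ can be joined inside $\{|z|=r+w\}$ by at most $d+1$ axis-parallel segments. Indeed, after at most one move of $x'$ there are $i\neq j$ with $|x'_i|=|y'_j|=r+w$. We then correct coordinate $j$ first and the other coordinates afterwards. Each segment has length at most $2(r+w)\leq8R$, and all points within distance $w$ of it lie in $\Sigma_r$. By \eqref{eq-scales} and Proposition~\ref{prop-tube}, $\chi(x',y')\geq cM^{-d-1}$. Altogether $\chi(x,y)\geq cM^{-41d+31}\geq M^{-41d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-coarse}]
We may assume that $\mathsf v$ is the origin. Let $q=\lfloor(R-1)/(2w+1)\rfloor$. By \eqref{eq-scales}, $q\geq M^{42d-1}/3$.

For (G1), let $z_i=i(2w+1)\mathbf e_2\in B_{\mathsf v}$ for $0\leq i\leq q$. The tubes $\Ball([z_i,z_i+5R\mathbf e_1],w)$ are disjoint and lie in $\Lambda_{7R}$. Reveal them in turn. By \eqref{eq-conditional} and Proposition~\ref{prop-tube}, the $i$-th tube connects $z_i$ to $z_i+5R\mathbf e_1$ with conditional probability at least $c/M$. So (G1) fails with probability at most $(1-c/M)^q\leq e^{-M^2}$.

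For (G2), fix $x,y\in\Lambda_{2R}$. For $0\leq i\leq q$ put $r_i=2R+1+i(2w+1)\leq3R$, and let $F_i$ be the set of edges with an endpoint in $\Lambda_{r_i-1}$. Let $\mathcal E_i$ be the event that the open edges of $F_i$ join each of $x$ and $y$ to $\{|z|=r_i\}$, but do not join $x$ to $y$. These events decrease with $i$. If $x$ and $y$ violate (G2), then $\mathcal E_q$ occurs.

Condition on a configuration on $F_i$ that belongs to $\mathcal E_i$, where $i<q$. Choose vertices $x',y'$ of norm $r_i$ that are joined in $F_i$ to $x,y$ respectively. We have $E(\Sigma_{r_i})\subset F_{i+1}\setminus F_i$. By \eqref{eq-conditional} and Lemma~\ref{lem-shell}, $x'$ and $y'$ are connected in $\Sigma_{r_i}$ with conditional probability at least $M^{-41d}$, and then $\mathcal E_{i+1}$ fails. Hence
\[
\phi^\xi_F(\mathcal E_q)\leq(1-M^{-41d})^q\leq e^{-M^2/3}.
\]
Summing over $x$ and $y$, the probability that $\mathsf v$ is bad is at most $e^{-M^2}+CR^{2d}e^{-M^2/3}\leq e^{-M}$.
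\end{proof}

\section{Influence from flipping the disorder}\label{sec-flip}

It remains to prove Lemma~\ref{lem-flip}. We combine a concentration estimate, as in \cite{DZ}, with the multiscale approximation of sets from \cite{Cha83,FFS84}. For a finite set $\mathsf A$, put $X_{\mathsf A}=\lambda^{-1}\log(\mathcal Z(h^A)/\mathcal Z(h))$, where $A=r\mathsf A+\{0,\ldots,r-1\}^d$. Note that $X_\emptyset=0$.

\subsection{Concentration of increments}

We claim that for finite sets $\mathsf A\neq\mathsf A'$ and $t>0$,
\begin{equation}\label{eq-increment}
\PP(X_{\mathsf A}-X_{\mathsf A'}>t)\leq\exp\Big(-\frac{t^2}{16s^2|\mathsf A\triangle\mathsf A'|}\Big).
\end{equation}
Condition on the field outside $\Delta=A\triangle A'$. Reversing the field on $\Delta$ exchanges $h^A$ and $h^{A'}$. So $X_{\mathsf A}-X_{\mathsf A'}$ is an odd function of $h|_\Delta$, and its conditional mean is zero. It is Lipschitz in each coordinate with constant $\ell=2\beta\eps/\lambda$. If $f$ is an $\ell$-Lipschitz function and $h'_x$ is an independent copy of $h_x$, then Jensen's inequality and \eqref{eq-subgaussian} give
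\[
\EE e^{\theta(f(h_x)-\EE f(h_x))}\leq\EE\cosh\big(\theta(f(h_x)-f(h'_x))\big)\leq\EE\cosh\big(\theta\ell(h_x-h'_x)\big)\leq e^{\theta^2\ell^2}.
\]
Revealing the coordinates in $\Delta$ one at a time, we get
\[
\EE e^{\theta(X_{\mathsf A}-X_{\mathsf A'})}\leq e^{\theta^2\ell^2|\Delta|}=e^{4\theta^2s^2|\mathsf A\triangle\mathsf A'|}.
\]
Markov's inequality, optimized over $\theta$, gives \eqref{eq-increment}.

\subsection{Proof of Lemma~\ref{lem-flip}}

Fix $n$ and $\mathsf A\in\mathfrak A_n(\mathsf v)$. Let $\mathsf K\supset\pare\mathsf A\cup\{\mathsf v\}$ be connected with $|\mathsf K|\leq n$. In particular $|\partial\mathsf A|\leq2dn$. For $k\geq0$, a \emph{$k$-cube} is a set $2^k\mathsf u+\{0,\ldots,2^k-1\}^d$. Let $\mathsf A_k$ be the union of the $k$-cubes that have more than half of their vertices in $\mathsf A$. Thus $\mathsf A_0=\mathsf A$.

For a rectangular box $\mathsf P$ with sides at most $2^{k+1}$, we have
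\begin{equation}\label{eq-iso}
\min\{|\mathsf P\cap\mathsf A|,|\mathsf P\setminus\mathsf A|\}\leq C2^k|\partial\mathsf A\cap E(\mathsf P)| .
\end{equation}
To see this, join each point of $\mathsf P\cap\mathsf A$ to each point of $\mathsf P\setminus\mathsf A$ by changing the coordinates in order. Every such path uses an edge of $\partial\mathsf A$, and each edge is used at most $C2^k|\mathsf P|$ times. Summing \eqref{eq-iso} over $k$-cubes gives $|\mathsf A\triangle\mathsf A_k|\leq C2^kn$, and so
\begin{equation}\label{eq-approx}
|\mathsf A_k\triangle\mathsf A_{k+1}|\leq C2^kn .
\end{equation}

A \emph{face} of $\mathsf A_k$ is a pair of adjacent $k$-cubes of which exactly one lies in $\mathsf A_k$. The finite set $\mathsf A_k$ is determined by its faces. By \eqref{eq-iso}, the union of the two cubes of a face contains at least $c2^{k(d-1)}$ edges of $\partial\mathsf A$. Hence every face meets $\mathsf K$, and the number of faces is at most
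\[
n_k=C_2\,n\,2^{-k(d-1)}
\]
for some $C_2=C_2(d)\geq1$. In particular $\mathsf A_k=\emptyset$ when $n_k<1$.

Suppose $n_k\geq1$. We count the possible sets $\mathsf A_k$ as $\mathsf A$ ranges over $\mathfrak A_n(\mathsf v)$. Traverse $\mathsf K$ by a walk of length at most $2n$ started at $\mathsf v$, and mark its position every $2^{k(d-1)}$ steps. There are at most $Cn_k$ marks, and each has at most $C^{k+1}$ possible positions given the previous one. Every face is within distance $2^{k(d-1)}$ of a mark. So, given the marks, the faces form a subset of size at most $n_k$ of a known set of size at most $C^{k+1}n_k$. There are at most $(eC^{k+1})^{n_k}$ such subsets. It follows that there are at most $e^{C(k+1)n_k}$ possible sets $\mathsf A_k$. A bound of the same form holds for the pairs $(\mathsf A_k,\mathsf A_{k+1})$.

We have $X_{\mathsf A}=\sum_{k:\,n_k\geq1}(X_{\mathsf A_k}-X_{\mathsf A_{k+1}})$. If $X_{\mathsf A}>n$, then for some $k$ the $k$-th term exceeds $n/(2(k+1)^2)$. By \eqref{eq-increment} and \eqref{eq-approx},
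\[
\PP\Big(\max_{\mathsf A\in\mathfrak A_n(\mathsf v)}X_{\mathsf A}>n\Big)\leq\sum_{k:\,n_k\geq1}\exp\Big(\frac{C(k+1)n}{2^{k(d-1)}}-\frac{cn}{s^2\,2^k(k+1)^4}\Big).
\]
Since $d\geq3$, the sequence $(k+1)^52^{-k(d-2)}$ is bounded. So for small $s$ the first term in the exponent is at most half of the second. Also, $n_k\geq1$ implies $4^k\leq C_2n$, and hence $2^k(k+1)^4\leq Cn^{2/3}$. The last display is therefore at most $Cn\exp(-cn^{1/3}/s^2)$. Summing over $n\geq1$ completes the proof. \qed

\end{document}
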